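\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ran}{r_{\mathrm{an}}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rank}{rank}

\title{Simultaneous prime twists of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

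\begin{abstract}
For every elliptic curve $E/\Q$ and every imaginary quadratic field $K$ satisfying the Heegner hypothesis, we show that a positive proportion of the prime twists of $E$ have analytic rank one over $K$. The proportion is bounded below by an absolute constant, and the twist may be prescribed at finitely many places. This comes from a theorem on simultaneous prime twists of two elliptic curves. We also show that more than $2/5$ of the prime twists of any elliptic curve over $\Q$ have analytic rank at most one. We prove these statements for $2^\infty$-Selmer coranks, and pass to analytic ranks by the recent $2$-converse theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Prime twists and Silverman's conjecture}

Write $E^{(d)}$ for the twist of an elliptic curve $E/\Q$ by $\Q(\sqrt d)$. We call it a \emph{prime twist} when $d=\pm\ell$ for a prime $\ell$. The basic expectation about such twists is recorded in \cite{Ono,OS}.

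\begin{conjecture}[Silverman]\label{conj}
For any $E/\Q$, rank zero and positive rank each occur for a positive proportion of the prime twists of $E$.
\end{conjecture}

\begin{remark}
Special cases appear in \cite{Ono,OS,CLTZ,CLZ}. Smith \cite{Smi25} showed that $100\%$ of \emph{all} quadratic twists of $E$ have $2^\infty$-Selmer corank at most one. With the $2$-converse theorem this yields Goldfeld's conjecture \cite{OAI}, and hence simultaneous non-vanishing for several curves \cite{Dia}; see also \cite{FN}. Density-one statements give no information on prime twists, which form a set of density zero.
\end{remark}

Kriz and Li \cite{KL} obtain a finer conclusion for certain curves. They fix an imaginary quadratic field $K$ satisfying the Heegner hypothesis, meaning that all primes dividing the conductor of $E$ split in $K$, and find signed primes $d$ with $\ran(E^{(d)}/K)=1$. This controls the two curves $E^{(d)}$ and $E^{(dd_K)}$ at once, where $d_K$ is the discriminant of $K$. They assume that $E(\Q)[2]\cong\Z/2\Z$, that $E$ has no rational cyclic $4$-isogeny, that $2$ splits in $K$, and that a normalized $2$-adic logarithm of the Heegner point is a unit. Their paper \cite{KL16} treats $E(\Q)[2]=0$ under the last two assumptions. Our aim is to reach the same conclusion, for a positive proportion of primes, with none of these assumptions.

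\subsection{Main results}

Let $\Sigma$ be a finite set of places containing $2$, $\infty$ and the bad primes of the curves under discussion. A \emph{$\Sigma$-class} is a nonempty set $\cC$ consisting of all $d=\pm\ell$, $\ell\notin\Sigma$, with a given image in $\prod_{v\in\Sigma}\Q_v^\times/\Q_v^{\times2}$. The root number of $E^{(d)}$ is constant on $\cC$, and we denote it by $w(E,\cC)$. A \emph{Chebotarev subset} of $\cC$ is one defined by a condition on the Frobenius class of $\ell$ in a finite Galois extension of $\Q$. Its density always means natural density relative to $\cC$.

\begin{theorem}\label{thm:heegner}
Let $E/\Q$ be any elliptic curve, of conductor $N$, and let $K$ be any imaginary quadratic field satisfying the Heegner hypothesis for $N$. Let $\Sigma$ contain the places dividing $2Nd_K\infty$. Then every $\Sigma$-class $\cC$ has a Chebotarev subset of density at least $1/600$ on which
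\[
\ran(E^{(d)}/K)=\rank E^{(d)}(K)=1,\qquad
\ran(E^{(d)}/\Q)=\rank E^{(d)}(\Q)=\frac{1-w(E,\cC)}2 .
\]
\end{theorem}

This rests on two theorems about the corank $r_2(E)$ of $\Sel_{2^\infty}(E/\Q)$. The first concerns one curve.

\begin{theorem}\label{thm:single}
Let $E/\Q$ be an elliptic curve. Every $\Sigma$-class $\cC$ has a Chebotarev subset on which $r_2(E^{(d)})=(1-w(E,\cC))/2$, with at least the following density.
\[
\begin{array}{l|c|c}
 & w(E,\cC)=+1 & w(E,\cC)=-1\\ \hline
\textup{(I) } E(\Q)[2]=0 & 1/3 & 5/6\\
\textup{(II) } E(\Q)[2]\cong\Z/2\Z,\ \textup{no rational cyclic 4-isogeny} & 1/4 & 3/4\\
\textup{(III) all other curves} & 2/9 & 7/12
\end{array}
\]
The bounds in the last column are strict.
\end{theorem}

The second concerns two curves, which need not be related.

\begin{theorem}\label{thm:pair}
Let $E_1,E_2$ be elliptic curves over $\Q$ and let $\cC$ be a $\Sigma$-class. Assume that for at least one $i$ we have $w(E_i,\cC)=-1$ or $E_i(\Q)[2]=0$. Then $\cC$ has a Chebotarev subset of density at least $1/600$ on which
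\[
r_2(E_i^{(d)})=\frac{1-w(E_i,\cC)}{2}\qquad\text{for both } i=1,2.
\]
\end{theorem}

To pass to analytic ranks we quote the following result of the preprint \cite{OAI}; see also \cite{BT} for corank zero. The proofs of Theorems \ref{thm:single} and \ref{thm:pair} do not use it.

\begin{theorem}[{\cite[Thm.~1.1]{OAI}}]\label{thm:converse}
If $E/\Q$ is an elliptic curve with $r_2(E)\le1$, then $\ran(E/\Q)=\rank E(\Q)=r_2(E)$, and the Tate--Shafarevich group of $E$ is finite.
\end{theorem}

Changing only the real component of a class reverses the root number, so each sign occurs for half of the signed primes. Theorems \ref{thm:single} and \ref{thm:converse} therefore give a quantitative form of Conjecture \ref{conj}.

\begin{corollary}
For every $E/\Q$, the prime twists of analytic and algebraic rank $0$ have lower density at least $1/9$, and those of analytic and algebraic rank $1$ have lower density at least $7/24$. Together they make up more than $2/5$ of all prime twists, and more than half in cases \textup{(I)} and \textup{(II)}.
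\end{corollary}

\begin{remark}
One expects density one in Theorems \ref{thm:heegner}--\ref{thm:pair} (for subsets that need not be Chebotarev), and no assumption in Theorem \ref{thm:pair}. We prove neither. Our method stops at the second descent, and Example \ref{ex:obstruction} shows how that descent can fail for the excluded pairs.
\end{remark}

\subsection{What is new in the proof}

We replace congruences of Heegner points by the Cassels--Tate pairing. Smith \cite{Smi16} showed that its variation under quadratic twist is governed by Frobenius elements. Harpaz \cite{Har} and Morgan \cite{Mor} used this to construct twists with a prescribed pairing, building on the first descent arguments of Mazur and Rubin \cite{MR}. The cochain $\gamma$ in \S\ref{sec:form} comes from this line of work. The idea of using an isogenous curve to deal with degenerate Selmer classes is from \cite{Smi25}.

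The new step is to work with cocycles vanishing on an inertia group at $\ell$, in place of cohomology classes. This gives one vector space $Z$ for the whole class $\cC$, with a bilinear form $\omega_\sigma$ that depends only on the Frobenius element $\sigma$ and whose kernel bounds $r_2(E^{(d)})$. No restriction on the splitting of $\ell$ or on rational torsion is needed. The mean size of the kernel leads to Theorem \ref{thm:single}. The resulting densities are in general too small for the sets attached to two curves to be forced to meet. However, replacing $\sigma$ by $\sigma\tau^2$ changes each form by a form of rank at most two, and we use these moves to shrink one kernel without enlarging the other.

\section{Examples}

\begin{example}
The curve $E=X_0(15)$ has full rational $2$-torsion and a rational cyclic $4$-isogeny. The field $K=\Q(\sqrt{-11})$ satisfies the Heegner hypothesis, but $2$ is inert in it. The curve $E:y^2=x^3-34^2x$ has rank two, so its Heegner point over $K=\Q(\sqrt{-15})$ is torsion. Neither pair $(E,K)$ is covered by \cite{KL}, and Theorem \ref{thm:heegner} applies to both.
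\end{example}

\begin{example}\label{ex:obstruction}
Let $E_1:y^2=x^3-x$ and $E_2=E_1^{(17)}$. Let $\cC$ consist of the positive primes $\ell\equiv1\pmod 8$ that are non-residues modulo $17$. For $n\in\{\ell,17\ell\}$ the curve $E_1^{(n)}$ has $2$-Selmer rank two modulo torsion. The Cassels--Tate pairing on this plane is nonzero exactly when $1+\sqrt{-1}$ is a non-residue modulo an odd number of the primes dividing $n$ (cf.\ \cite{LT,Wang}). Now $1+4$ is a non-residue modulo $17$. So for every $\ell\in\cC$ the pairing vanishes for exactly one of $E_1^{(\ell)}$ and $E_2^{(\ell)}$. This example is not used below.
\end{example}

\section{A criterion for prime twists}

\subsection{A space of cocycles}

Fix $E$, $\Sigma$ and $\cC$. Put $V=E[2]$, with Weil pairing $e:V\times V\to\mu_2=\F_2$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$, and let $\Phi$ be its closed subgroup generated by squares. By quadratic reciprocity, $\cC$ consists of the $d=\pm\ell$ of one fixed sign for which the Frobenius elements at $\ell$ lie in one fixed coset $C$ of $\Phi$. We write $\mu$ for the Haar probability measure on a profinite group or on $C$. Cochains are continuous, and $\partial$ is the differential.

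Let $d=\pm\ell\in\cC$, and let $\chi:G_\Q\to\F_2$ be its character. We identify $A=E^{(d)}[2^\infty]$ with $E[2^\infty]$, with the action multiplied by $(-1)^\chi$; thus $A[2]=V$. Choose decomposition groups $G_v$, and let $I_\ell\subset G_\ell$ be the inertia group. Note that $A^{I_\ell}=V$. A local class or cocycle with values in $A$ or $A[2^k]$ is \emph{Kummer} if it dies in $H^1(\Q_v,E^{(d)})$.

Let $\cL_v\subset H^1(\Q_v,V)$ consist of the Kummer classes if $v\in\Sigma$, and of the unramified classes for all other $v$, \emph{including $v=\ell$}. Each $\cL_v$ is its own annihilator under local duality, and for all $v\ne\ell$ it is the group of Kummer classes. Let $W\subset H^1(G,V)$ be the Selmer group defined by the $\cL_v$, and put
\[
Z=\{a\in Z^1(G,V):[a]\in W\}.
\]
These finite groups depend on $\cC$ but not on $d$. Finally let
\[
X_d=\{x\in Z^1(G_\Q,A): x|_{I_\ell}=0,\ \text{and $x$ is Kummer at every $v\ne\ell$}\}.
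\]

\begin{lemma}\label{lem:X}
We have $X_d[2]=Z$ and $r_2(E^{(d)})\le\dim 2X_d[4]$.
\end{lemma}

\begin{proof}
For $v\notin\Sigma$, a cocycle with values in $V$ has unramified class at $v$ if and only if it vanishes on an inertia group at $v$. This gives the first claim. Hence the $2$-primary group $X_d$ is cofinitely generated, and its corank is at most $\dim 2X_d[4]$. Every class in $\Sel_{2^\infty}(E^{(d)})$ is trivial on $G_\ell$, because $E^{(d)}(\Q_\ell)\otimes\Q_2/\Z_2=0$. It therefore has a representative in $X_d$, so the corank of $X_d$ is at least $r_2(E^{(d)})$.
\end{proof}

\subsection{The bilinear form}\label{sec:form}

We use the duality theorems of \cite[Ch.~I]{Mil}. In particular, $H^2(G,\F_2)$ injects into $\bigoplus_{v\in\Sigma}H^2(G_v,\F_2)$, and $H^3(G,\F_2)\cong H^3(G_\infty,\F_2)$.

Let $a,b\in Z$. Choose $\hat a\in C^1(G,E[4])$ with $2\hat a=a$. Viewed as a cochain with values in $A[4]$, it has differential $\partial\hat a+\chi\cup a$. For $v\neq\ell$ choose a Kummer cocycle $a_v:G_v\to A[4]$ with $2a_v=a|_{G_v}$. Then $\hat a-a_v$ takes values in $V$. Choose $\gamma\in C^1(G,\F_2)$ and $\epsilon\in C^2(G,\F_2)$ with
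\[
\partial\gamma=a\cup b,\qquad \partial\epsilon=\partial\hat a\cup b .
\]
Here $\gamma$ exists because the $\cL_v$ are isotropic. The cochain $\epsilon$ exists because on $G_\infty$ the cocycle $\partial\hat a\cup b$ is the differential of $(\hat a-a_\infty)\cup b+\chi\cup\gamma$. Now
\[
\theta_v=(\hat a-a_v)\cup b+\epsilon+\chi\cup\gamma
\]
is a $2$-cocycle of $G_v$. For $\sigma\in C$ define
\[
\omega_\sigma(a,b)=\gamma(\sigma)+\sum_{v\in\Sigma}\inv_v\theta_v\in\F_2 .
\]

This is independent of the choices. Changing $\epsilon$ has no effect by reciprocity, and changing $a_v$ has none by isotropy. Adding $u\in C^1(G,V)$ to $\hat a$ is offset by adding $u\cup b$ to $\epsilon$. Adding a character $h$ to $\gamma$ has no effect because $h(\sigma)=\inv_\ell(\chi\cup h)=\sum_{v\in\Sigma}\inv_v(\chi\cup h)$. Since choices can be added, $\omega_\sigma$ is bilinear. It involves $\chi$ only at the places in $\Sigma$, so it does not depend on $d\in\cC$.

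\begin{lemma}\label{lem:formulas}
For $a,b\in Z$, $P\in V$, $\sigma\in C$ and $\tau\in G$ we have
\begin{gather}
\omega_\sigma(a,\partial P)=e(a(\sigma),\sigma P),\qquad \omega_\sigma(\partial P,b)=e(P,b(\sigma)),\label{eq:cob}\\
\omega_{\sigma\tau^2}(a,b)=\omega_\sigma(a,b)+e\bigl(a(\tau)+(1+\tau)\sigma^{-1}a(\sigma),\ \tau b(\tau)\bigr).\label{eq:move}
\end{gather}
There is a finite Galois extension $L/\Q$, unramified outside $\Sigma$, containing the fixed field of $\Phi$, and of $2$-power degree over $\Q(E[2])$, such that $\omega_\sigma$ depends only on $\sigma|_L$.
\end{lemma}

\begin{proof}
If $b=\partial P$, take $\gamma=a\cup P$ and $\epsilon=\partial\hat a\cup P$. Then $\theta_v=\partial((\hat a-a_v)\cup P)$. If $a=\partial P$, write $P=2Q$ and take $\hat a=\partial Q$, $a_v=\partial Q+\chi\cup P$, $\gamma=P\cup b$ and $\epsilon=0$. Here $a_v$ is the coboundary of $Q$ in $A[4]$, and $\theta_v=0$. This proves \eqref{eq:cob}.

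The equation $\partial\gamma=a\cup b$ says that $\gamma(gg')=\gamma(g)+\gamma(g')+e(a(g),gb(g'))$. Hence
\[
\gamma(\sigma\tau^2)=\gamma(\sigma)+e(a(\tau),\tau b(\tau))+e(a(\sigma),\sigma(1+\tau)b(\tau)),
\]
which is \eqref{eq:move}.

Let $\Phi_0$ be the kernel of the action of $\Phi$ on $V$, and let $\Phi_{i+1}$ be the closed subgroup generated by the squares in $\Phi_i$. These are open normal subgroups of $G$. Every $b\in Z$ vanishes on $\Phi_1$, so by \eqref{eq:move} we may take for $L$ the fixed field of $\Phi_2$.
\end{proof}

\subsection{The kernel}

Let $R_\sigma\subset Z$ be the left kernel of $\omega_\sigma$. By \eqref{eq:cob}, every element of $R_\sigma$ vanishes at $\sigma$.

\begin{proposition}\label{prop:kernel}
For all $\sigma\in C$, the space $R_\sigma$ is also the right kernel of $\omega_\sigma$, and $(-1)^{\dim R_\sigma}=w(E,\cC)$. If $d=\pm\ell\in\cC$ and $\sigma$ is the image of a Frobenius element of $G_\ell$, then $R_\sigma=2X_d[4]$.
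\end{proposition}

\begin{proof}
By Lemma \ref{lem:formulas} and Chebotarev's theorem we may assume throughout that $\sigma$ is such a Frobenius element. Put $Z_\sigma=\{a\in Z:a(\sigma)=0\}$; its elements vanish on $G_\ell$. If $x\in X_d$, then $x(G_\ell)\subset A^{I_\ell}=V$, since $x$ vanishes on the normal subgroup $I_\ell$. So $2X_d[4]\subset Z_\sigma$.

\emph{The left kernel.} Let $a\in Z_\sigma$ and $b\in Z$. Take $\hat a$ to vanish wherever $a$ does, put $a_\ell=0$, and define $\theta_\ell$ by the same formula as the other $\theta_v$. The image of $G_\Q$ in $\mathrm{Aut}(V)$ has cyclic Sylow $2$-subgroups, so $H^1(\Q,V)$ has no nonzero locally trivial class. By duality neither has $H^2(\Q,V)$. Since $a$ lifts to $A[4]$ locally everywhere, there is thus a cocycle $x:G_\Q\to A[4]$ with $2x=a$.

Reciprocity for the global cocycle $(\hat a-x)\cup b+\epsilon+\chi\cup\gamma$ gives $\sum_v\inv_v\theta_v=\sum_v\inv_v((x-a_v)\cup b)$. For $v\notin\Sigma\cup\{\ell\}$ the cocycle $\theta_v$ is unramified, so it has invariant $0$. On $G_\ell$ both $\epsilon$ and $\gamma$ are unramified cocycles and $\theta_\ell=\epsilon+\chi\cup\gamma$, so $\inv_\ell\theta_\ell=\gamma(\sigma)$. Therefore
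\begin{equation}\label{eq:ctp}
\omega_\sigma(a,b)=\sum_v\inv_v\bigl((x-a_v)\cup b\bigr).
\end{equation}
The Poitou--Tate sequence $H^1(\Q,V)\to\bigoplus_vH^1(\Q_v,V)/\cL_v\to W^*$ is exact. So $a\in R_\sigma$ if and only if $x$ can be chosen with $[x-a_v]\in\cL_v$ for all $v$. These conditions say precisely that $x\in X_d$. Hence $R_\sigma=2X_d[4]$.

\emph{The right kernel.} Let $a\in Z$, and let $b=2y$ with $y\in X_d[4]$. Using the Weil pairing on $A[4]$, form the global cocycle $\eta=\hat a\cup y+\epsilon+\chi\cup\gamma$, with values in $\mu_4$. For $v\in\Sigma$ we have $\eta=\theta_v+a_v\cup y$, and the cup product of two Kummer classes is trivial. Outside $\Sigma\cup\{\ell\}$ the cocycle $\eta$ is unramified. On $G_\ell$ we have $b=0$, and $y$ is unramified with values in $V$. There $\hat a\cup y$ is the cup product of $a$ and $y$ with respect to $e$, so $\hat a\cup y$, $\epsilon$ and $\gamma$ are all unramified cocycles. Thus $\inv_\ell\eta=\gamma(\sigma)$, and reciprocity gives $\omega_\sigma(a,b)=0$. So the right kernel contains $R_\sigma$, and the two have the same dimension.

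\emph{Parity.} Put $s=\dim V^\sigma$ and $t=\dim V^G$. Let $W_0\subset W$ consist of the classes trivial on $G_\ell$, so that $\dim Z_\sigma=\dim W_0+s-t$. The space $R_\sigma$ is the kernel of the map $Z_\sigma\to W^*$ given by $\omega_\sigma$. The quotient $W/W_0$ embeds in $V/(\sigma-1)V$, which is dual to $V^\sigma$. So by \eqref{eq:cob} the coboundaries in $Z_\sigma$ map onto $(W/W_0)^*$. By \eqref{eq:ctp}, the induced map $W_0\to W_0^*$ is the restriction of the Cassels--Tate pairing of $E^{(d)}$ \cite[I.6.9]{Mil}. This pairing is alternating \cite{Cas}, so it has even rank. Hence
\[
\dim R_\sigma\equiv\dim W+s-t\pmod 2 .
\]
The local conditions defining $W$ and $\Sel_2(E^{(d)})$ differ only at $\ell$. There they are the Kummer images for $E$ and $E^{(d)}$, which have dimension $s$ and intersect trivially \cite[Lem.~2.11]{MR}. The comparison theorem for Lagrangian local conditions \cite[Thm.~3.9, Lem.~5.2]{KMR} then gives $\dim\Sel_2(E^{(d)})\equiv\dim W+s \pmod 2$. Finally $\dim\Sel_2(E^{(d)})-t\equiv r_2(E^{(d)})\pmod 2$ by \cite{Cas}, and $(-1)^{r_2(E^{(d)})}=w(E,\cC)$ by Monsky \cite{Mon}.
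\end{proof}

Conjugate choices of $G_\ell$ give isomorphic groups $X_d$, so $\dim R_\sigma$ is a class function. With Lemma \ref{lem:X} and Monsky's theorem we obtain our criterion.

\begin{corollary}\label{cor:criterion}
The $d\in\cC$ whose Frobenius elements satisfy $\dim R_\sigma\le1$ form a Chebotarev subset of density $\mu\{\sigma\in C:\dim R_\sigma\le1\}$. For these $d$ we have $r_2(E^{(d)})=(1-w(E,\cC))/2$.
\end{corollary}

\subsection{Moving the Frobenius element}

For a space $R$ of cocycles, put $R(\tau)=\{a(\tau):a\in R\}$.

\begin{lemma}\label{lem:move}
Let $R=R_\sigma$ and $R'=R_{\sigma\tau^2}$. The elements of $R$ vanishing at $\tau$ are the same as those of $R'$. Moreover:
\begin{enumerate}
\item if $R(\tau)=V$, then $\dim R'=\dim R-2$;
\item if $R(\tau)$ is a line, then $\dim R'=\dim R$ and $\tau R'(\tau)=R(\tau)$;
\item if $R(\tau)=0$, then $R'=R$ or $R'(\tau)=V$.
\end{enumerate}
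\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:move}, on viewing $R$ and $R'$ as right kernels. Since $\dim R\equiv\dim R'\pmod 2$, we get $\dim R(\tau)\equiv\dim R'(\tau)\pmod2$. Taking $a\in R$ and $b\in R'$ in \eqref{eq:move} shows that $R(\tau)$ is orthogonal to $\tau R'(\tau)$. The three statements follow.
\end{proof}

\section{Proof of Theorem \ref{thm:single}}

Suppose that $|R_\sigma|$ has mean at most $\kappa$ on a subset of $C$. As the parity of $\dim R_\sigma$ is fixed, the proportion of that subset on which $\dim R_\sigma\le1$ is at least
\begin{equation}\label{eq:markov}
\frac{4-\kappa}3\quad\text{if } w(E,\cC)=+1,\qquad \frac{8-\kappa}6\quad\text{if }w(E,\cC)=-1.
\end{equation}
Likewise the proportion on which $\dim R_\sigma\ge4$ is at most $(\kappa-1)/15$.

\subsection{Two counting lemmas}

Let a profinite group $\Gamma$ act on $V$ with $V^\Gamma\ne0$. Call a cocycle, or a space of cocycles, \emph{special} if it takes values in $\{0,T\}$ for some nonzero $T\in V^\Gamma$. A special cocycle has the form $hT$ with $h\in\Hom(\Gamma,\F_2)$. Call the other cocycles \emph{generic}.

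For a cocycle $a\ne0$, the set $\Gamma_a=\{\tau:a(\tau)=0\}$ is the stabilizer of $0$ under the affine action $P\mapsto\tau P+a(\tau)$. This action factors through a $2$-group. So $\Gamma_a$ is a subgroup of index $2$ if $a$ is special, and of index $4$ if $a$ is generic.

\begin{lemma}\label{lem:plane}
Let $R$ be a non-special plane of cocycles, and let $D(R)=\{\tau\in\Gamma:R(\tau)=V\}$.
\begin{enumerate}
\item We have $\mu(D(R))\ge1/4$. If all nonzero elements of $R$ are generic, then $\mu(D(R))\ge3/8$.
\item Let $\Gamma'$ be an open subgroup of index $2$ or $4$ with $\mu(D(R)\setminus\Gamma')<1/8$. Then $\Gamma'$ has index $2$, and $R$ has a basis of the form $hT,b$. For every such basis, $\Gamma'=\ker(h+h')$, where $h'(\tau)=e(T,b(\tau))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose all nonzero elements of $R$ are generic. The complement of $D(R)$ is then the union of three subgroups of index $4$. Any two of them meet in the same subgroup, of index at most $16$. So $\mu(D(R))\ge1-\frac34+\frac2{16}=\frac38$. If $\Gamma'$ has index $4$, then $\mu(D(R)\setminus\Gamma')\ge\frac38-\frac14$. If it has index $2$, each of the three subgroups has measure at most $\frac18$ outside $\Gamma'$, so $\mu(D(R)\setminus\Gamma')\ge\frac12-\frac38$.

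Otherwise $R$ has a basis $hT,b$. Then $h$ and $h'$ are nonzero characters, and $D(R)=\{h=h'=1\}$ has measure at least $\frac14$. If $\Gamma'$ has index $4$, then $\mu(D(R)\cap\Gamma')\le\frac18$. If $\Gamma'=\ker h''$ has index $2$, the set $\{h=h'=h''=1\}$ has measure at least $\frac18$ unless $h''=h+h'$.
\end{proof}

\begin{lemma}\label{lem:sym}
Let $U,U'$ be subspaces of equal dimension $n$ in a finite $\F_2$-vector space $H$, and let $\beta_0:U\times U'\to\F_2$ be bilinear. If $B$ is a uniformly random symmetric bilinear form on $H$, then $\beta=\beta_0+B|_{U\times U'}$ is perfect with probability at least $1/4$.
\end{lemma}

\begin{proof}
The probability is $1$ for $n=0$ and $1/2$ for $n=1$. Let $n\ge2$ and use induction. Write $U=U_1\oplus\langle x\rangle$ and $U'=U_1'\oplus\langle x'\rangle$ as follows. If $U\ne U'$, take $U_1,U_1'\supset U\cap U'$, so that $x,x'$ are independent modulo $U_1+U_1'$. If $U=U'$, take $U_1=U_1'$ and $x=x'$. In that case the alternating form $J(y,z)=\beta(y,z)+\beta(z,y)$ does not depend on $B$, and we take $x$ in its radical if the radical is nonzero.

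Let $p_k$ be the probability that $\beta_1=\beta|_{U_1\times U_1'}$ has corank $k$. A nonzero vector of $U_1$ lies in the left kernel of $\beta_1$ with probability $2^{1-n}$. So $\sum2^kp_k=2-2^{1-n}$, whence $3p_0+2p_1\ge2+2^{1-n}$.

Condition on $\beta_1$. If it is perfect, then $\beta$ is perfect with probability $1/2$, by varying $\beta(x,x')$. If it has corank one, with left and right kernels spanned by $y$ and $y'$, then $\beta$ is perfect exactly when $\beta(y,x')=\beta(x,y')=1$. This has probability at least $1/4$, unless $U=U'$, $y=y'$ and $J(y,x)=1$. In that event $J$ is non-degenerate, and $y$ is the unique nonzero vector in the radical of $J|_{U_1}$. So the event has probability at most $2^{1-n}$. Altogether $\beta$ is perfect with probability at least
\[
\tfrac12p_0+\tfrac14(p_1-2^{1-n})\ge\tfrac14+\tfrac18(p_0-2^{1-n}).
\]
This suffices, since $p_0=1/2$ for $n=2$ and $p_0\ge1/4$ for $n\ge3$.
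\end{proof}

\subsection{Curves without rational 2-torsion}

\begin{proposition}\label{prop:irred}
Let $M\subset\Phi$ be an open normal subgroup of $G$ with $V^M=0$, and let $M_0$ be the kernel of its action on $V$. On a coset $\sigma_0M_0\subset C$, the mean of $|R_\sigma|$ is at most $3+(|V^{\sigma_0}|-3)/|W|$. On each coset of $M$ in $C$, the mean is less than $3$.
\end{proposition}

\begin{proof}
The group $\Phi$ acts on $V$ through $A_3$, so $[M:M_0]=3$. Since $V^M=0$, restriction $H^1(G,V)\to\Hom(M_0,V)$ is injective. As $V$ is irreducible, every nonzero class maps $M_0$ onto $V$.

Let $a$ be one of the $4(|W|-1)$ elements of $Z$ that are not coboundaries. Then $a(\sigma)=0$ on a quarter of $\sigma_0M_0$. This quarter is stable under $\sigma\mapsto\sigma\tau^2$ for $\tau\in M_0$. By \eqref{eq:move}, the distribution on it of $\omega_\sigma(a,\cdot)\in W^*$ is invariant under adding the functionals $b\mapsto e(a(\tau),b(\tau))$. By Lemma \ref{lem:plane}(1) for $\Gamma=M_0$, their common kernel is $\{0,[a]\}$, so they generate a group of order $|W|/2$. Thus $a\in R_\sigma$ with probability at most $1/(2|W|)$.

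By \eqref{eq:cob}, a nonzero coboundary $\partial P$ lies in $R_\sigma$ only if $P\in V^{\sigma_0}$ and the functional $b\mapsto e(P,b(\sigma))$ vanishes. For such $P$ this functional is uniformly distributed in $W^*$. Summing, the mean is at most
\[
1+\frac{2(|W|-1)}{|W|}+\frac{|V^{\sigma_0}|-1}{|W|},
\]
as claimed. For the last statement, $|V^\sigma|$ has mean $2$ on either coset of $A_3$ in $S_3$.
\end{proof}

In case (I) we may take $M=\Phi$. Theorem \ref{thm:single} then follows from \eqref{eq:markov} and Corollary \ref{cor:criterion}.

\subsection{Curves with rational 2-torsion}\label{sec:torsion}

Now assume $V^G\ne0$. The letter $T$ denotes a nonzero element of $V^G$, and $Z_T\subset Z$ is the space of cocycles with values in $\{0,T\}$. Since $\partial T=0$, \eqref{eq:cob} shows that $a(\sigma)\in\{0,T\}$ for all $a\in Z$ and $\sigma\in C$. So \eqref{eq:move} becomes
\begin{equation}\label{eq:move2}
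\omega_{\sigma\tau^2}=\omega_\sigma+\psi_\tau,\qquad\psi_\tau(a,b)=e(a(\tau),\tau b(\tau)).
\end{equation}
Consequently $\omega_\sigma$ is uniformly distributed in a coset of the span of the forms $\psi_\tau$.

Let $U_T$ be the span of the spaces $R_\sigma\cap Z_T$ for $\sigma\in C$, and put
\[
\delta_T=\dim Z/Z_T-\dim U_T .
\]

\begin{lemma}\label{lem:isogeny}
After replacing $E$ by a curve linked to it by an isogeny of $2$-power degree, we have $\delta_T\ge0$ for all $T$.
\end{lemma}

\begin{proof}
Let $\phi:E\to E'$ have kernel $\{0,T\}$, and let the dual $\hat\phi$ have kernel $\{0,T'\}$. They induce maps between $X_d$ and $X_d'$. The resulting maps between $Z$ and $Z'$ do not depend on $d$, and have kernels $Z_T$ and $Z'_{T'}$. If $a=2x\in Z_T$ with $x\in X_d$, then $\phi x\in X_d'[2]=Z'$ and $a=\hat\phi(\phi x)$. So $U_T\subset\hat\phi(Z')$ by Proposition \ref{prop:kernel}, and $\delta_T\ge\dim\phi(Z)-\dim\hat\phi(Z')$. By symmetry $\delta_T+\delta_{T'}\ge0$.

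As long as some $\delta_T$ is negative, pass to the quotient by $T$. By the last inequality, no step is the dual of the previous one, so the composite isogenies are cyclic. The process stops, because the isogeny class is finite and all endomorphisms defined over $\Q$ lie in $\Z$.
\end{proof}

Isogenies preserve coranks and root numbers, so \emph{from now on we make this replacement}. The chosen curve may depend on $\cC$.

Each $\psi_\tau$ vanishes on $Z_T\times Z_T$, so the restriction of $\omega_\sigma$ to $Z_T\times Z_T$ does not depend on $\sigma$. Hence $\omega_\sigma(U_T,Z_T)=0$, and $\omega_\sigma$ induces a pairing
\[
\beta_\sigma:U_T\times Z/Z_T\to\F_2 .
\]
Its left kernel is $R_\sigma\cap Z_T$. Its right kernel contains the image of $R_\sigma$ and has dimension $\delta_T+\dim(R_\sigma\cap Z_T)$. In particular,
\begin{equation}\label{eq:delta}
R_\sigma\cap Z_T=0\quad\Longrightarrow\quad\dim R_\sigma\le\delta_T .
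\end{equation}
Embed $U_T$ and $Z/Z_T$ in $H=\Hom(G,\F_2)$ by $hT\mapsto h$ and $b\mapsto e(T,b(\cdot))$. Then $\psi_\tau$ induces the form $(h,h')\mapsto h(\tau)h'(\tau)$. These forms span all symmetric bilinear forms on $H$.

\begin{proposition}\label{prop:mean}
On average over $C$, the space $R_\sigma$ contains fewer than $2$ generic elements, and fewer than $2^{-\delta_T}$ nonzero elements of $Z_T$. Hence the mean of $|R_\sigma|$ is less than $3+\sum_T2^{-\delta_T}\le6$.
\end{proposition}

\begin{proof}
Put $a^\perp=\{b\in Z:\psi_\tau(a,b)=0\text{ for all }\tau\}$. By \eqref{eq:move2}, the probability that $a\in R_\sigma$ is at most $|a^\perp|/|Z|$. A product of two nonzero elements of $H$ is a nonzero function. So $a^\perp=Z_T$ for nonzero $a\in U_T$, which gives the second bound.

For the same reason, if $a$ is generic then $a^\perp$ contains no nonzero special cocycle. If it contained a plane $R$, Lemma \ref{lem:plane}(2) would give $\tau$ with $R(\tau)=V$ and $a(\tau)\ne0$, which is absurd. So $|a^\perp|\le2$, which gives the first bound.
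\end{proof}

\subsection{End of the proof}

Let $m$ be the number of points $T$, and let $p=\mu\{\sigma\in C:\dim R_\sigma\le1\}$. In case (II) both curves in the $2$-power isogeny class have $m=1$. In case (III) we have $m\in\{1,3\}$.

If some $\delta_T=0$, then Lemma \ref{lem:sym} and \eqref{eq:delta} show that $R_\sigma=0$ with probability at least $1/4$. In particular
\begin{equation}\label{eq:odd}
w(E,\cC)=-1\quad\Longrightarrow\quad\delta_T\ge1\text{ for all }T.
\end{equation}
So when $w(E,\cC)=-1$, the mean of $|R_\sigma|$ is less than $3+m/2$. By \eqref{eq:markov}, $p>3/4$ if $m=1$, and $p>7/12$ if $m=3$.

Let $w(E,\cC)=+1$. If some $\delta_T=0$, we have seen that $p\ge1/4$. If some $\delta_T=1$, then $p>1/2$ by Proposition \ref{prop:mean} and \eqref{eq:delta}. Otherwise the mean of $|R_\sigma|$ is less than $3+m/4$, which gives $p>1/4$ if $m=1$.

There remains the case $w(E,\cC)=+1$, $m=3$, with all $\delta_T\ge2$. Now every $a\in Z$ is a homomorphism vanishing on $C$, so $\omega_\sigma$ is alternating by \eqref{eq:ctp}. The form $\psi_\tau$ is the wedge product of two functionals depending linearly on $\tau\in G/\Phi$. Hence the Pfaffian of $\omega_\sigma+\psi_\tau$ is a polynomial of degree at most two in $\tau$. If $R_\sigma=0$, it is a nonzero function, so it is nonzero for at least a quarter of all $\tau$.

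Divide the $\sigma$ with $\dim R_\sigma=2$ into three sets: those where all nonzero elements of $R_\sigma$ are generic, those where $R_\sigma$ is special, and the rest. Call their measures $x$, $z$ and $y$ respectively. The measure of the pairs $(\sigma,\tau)$ with $R_\sigma\neq0$ and $R_{\sigma\tau^2}=0$ is at least $\frac38x+\frac14y$, by Lemmas \ref{lem:move} and \ref{lem:plane}. It is at most $\frac34p$, by the previous paragraph applied at $\sigma\tau^2$. So $3x+2y\le6p$. Counting special elements by Proposition \ref{prop:mean} gives $y+3z\le\frac34$. Adding these, $q=x+y+z$ satisfies $q\le2p+\frac14$. Therefore
\[
\tfrac{15}4\ge p+4q+16(1-p-q)\ge13-39p,
\]
and $p\ge\frac{37}{156}>\frac29$. Corollary \ref{cor:criterion} completes the proof of Theorem \ref{thm:single}. \qed

\section{Proofs of Theorems \ref{thm:pair} and \ref{thm:heegner}}

Apply Lemma \ref{lem:isogeny} to each $E_i$ that has rational $2$-torsion, and write $R^i_\sigma$ for the kernel attached to $E_i$. By Corollary \ref{cor:criterion}, it suffices to show that
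\[
Y_0=\{\sigma\in C:\dim R_\sigma^1\le1,\ \dim R^2_\sigma\le1\}
\]
has measure at least $1/600$. We use the following consequence of Fubini's theorem, for open and closed sets $Y,Y'\subset C$:
\begin{equation}\label{eq:fubini}
\mu\{\tau\in G:\sigma\tau^2\in Y'\}\ge c\ \text{ for all }\sigma\in Y\quad\Longrightarrow\quad\mu(Y')\ge c\,\mu(Y).
\end{equation}

\subsection{Two curves with rational 2-torsion}

We first show, for one curve as in \S\ref{sec:torsion}, how to move away from a special kernel.

\begin{lemma}\label{lem:escape}
Suppose that $0\ne R_\sigma\subset Z_T$. There is an open subgroup $G'\subset G$ of index at least $4$ with the following property. If $\tau\notin G'$ and $R_\sigma(\tau)\ne0$, then $R_{\sigma\tau^2}$ is not special and has the same dimension as $R_\sigma$.
\end{lemma}

\begin{proof}
Let $S\subset H$ be the right kernel of $\beta_\sigma$. Its dimension $\delta_T+\dim R_\sigma$ is at least $2$, by \eqref{eq:odd}. Let $G'$ be the common kernel of the characters in $S$, and let $\tau$ be as stated. By Lemma \ref{lem:move}(2) the dimension is unchanged, and there is $a\in R_{\sigma\tau^2}$ with $a(\tau)=T$. If $R_{\sigma\tau^2}$ were special, $a$ would lie in $Z_T$, hence in $U_T$. Choosing $h\in S$ with $h(\tau)=1$, we would get $0=\beta_{\sigma\tau^2}(a,h)=\beta_\sigma(a,h)+1=1$.
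\end{proof}

Suppose both curves have rational $2$-torsion. If both root numbers are $-1$, then $\mu(Y_0)\ge\frac7{12}+\frac7{12}-1=\frac16$. So assume $w(E_1,\cC)=+1$ and $w(E_2,\cC)=-1$. Let $Y$ be the set where $\dim R^1_\sigma=2$ and $\dim R^2_\sigma=1$. By Proposition \ref{prop:mean}, the set where $\dim R^1_\sigma\ge4$ has measure at most $\frac13$. Hence
\[
\mu(Y_0)+\mu(Y)\ge\tfrac7{12}-\tfrac13=\tfrac14 .
\]

For $\sigma\in Y$ let $\Gamma_\sigma=\{\tau\in G:R^2_\sigma(\tau)=0\}$, a subgroup of index $2$ or $4$. By Lemma \ref{lem:move}(2), every $\tau\notin\Gamma_\sigma$ has $\dim R^2_{\sigma\tau^2}=1$. Partition $Y$ into three sets:
\begin{itemize}
\item $Y_1$, where $R^1_\sigma$ is not special and $\mu(D(R^1_\sigma)\setminus\Gamma_\sigma)\ge1/8$;
\item $Y_2$, where $R^1_\sigma$ is not special and $\mu(D(R^1_\sigma)\setminus\Gamma_\sigma)<1/8$;
\item $Y_3$, where $R^1_\sigma$ is special.
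\end{itemize}
If $\sigma\in Y_1$ and $\tau\in D(R^1_\sigma)\setminus\Gamma_\sigma$, then $\sigma\tau^2\in Y_0$. So $\mu(Y_1)\le8\mu(Y_0)$ by \eqref{eq:fubini}.

Let $\sigma\in Y_2$. By Lemma \ref{lem:plane}(2), $\Gamma_\sigma$ has index $2$, so $R^2_\sigma$ is special. Let $\tau\notin\Gamma_\sigma$. For every basis $hT,b$ of $R^1_\sigma$ as in that lemma, exactly one of $h(\tau)$ and $h'(\tau)$ is $1$. Thus $R^1_\sigma(\tau)$ is a line, and $R^1_{\sigma\tau^2}$ is a plane.

This plane is not special. Indeed, suppose it lay in $Z_T$. By Lemma \ref{lem:move}, the nonzero element of $R^1_\sigma$ vanishing at $\tau$ would have the form $hT$, and $R^1_\sigma(\tau)$ would be $\{0,T\}$. This would give $h(\tau)=h'(\tau)=0$, a contradiction.

If moreover $\tau$ avoids the subgroup given by Lemma \ref{lem:escape} for $E_2$, then $\Gamma_{\sigma\tau^2}$ has index $4$, and so $\sigma\tau^2\in Y_1$. Such $\tau$ have measure at least $\frac12-\frac18$. Hence $\mu(Y_2)\le\frac83\mu(Y_1)$.

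Let $\sigma\in Y_3$. By Lemma \ref{lem:escape} for $E_1$, we have $\sigma\tau^2\in Y_1\cup Y_2$ as soon as $\tau$ avoids $\Gamma_\sigma$ and two subgroups of index at least $4$, namely $G'$ and $\{\tau:R^1_\sigma(\tau)=0\}$. Such $\tau$ have measure at least $1-\frac34$ if $\Gamma_\sigma$ has index $4$, and at least $\frac12-\frac28$ if it has index $2$. Hence $\mu(Y_3)\le4\mu(Y_1\cup Y_2)$.

Combining these bounds,
\[
\tfrac14\le\Bigl(1+5\cdot8\cdot\tfrac{11}3\Bigr)\mu(Y_0)=\tfrac{443}3\,\mu(Y_0),
\]
so $\mu(Y_0)>1/600$.

\subsection{A curve without rational 2-torsion}

Now suppose that $E_2(\Q)[2]=0$.

Assume first that $E_2$ has no point of order $2$ over $\Q(E_1[2])$. Then it has none over the field $L$ attached to $E_1$ by Lemma \ref{lem:formulas}. Let $M\subset\Phi$ be the subgroup of $G$ fixing $L$. On each coset of $M$ in $C$, the space $R^1_\sigma$ is constant, while $\dim R^2_\sigma\le1$ with probability at least $1/3$ by Proposition \ref{prop:irred}. So $\mu(Y_0)\ge\frac29\cdot\frac13$.

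Otherwise the two curves have the same $2$-division field, and we may identify $E_1[2]=E_2[2]=V$. If a root number is $-1$, then $\mu(Y_0)\ge\frac13+\frac56-1=\frac16$. So assume both are $+1$.

Let $G_0$ be the kernel of the action of $G$ on $V$. Put $C'=C\setminus G_0$ and
\[
Y=\{\sigma\in C':R^1_\sigma=0,\ \dim R^2_\sigma=2\}.
\]
By Proposition \ref{prop:irred}, each $|R^i_\sigma|$ has mean less than $3$ on $C'$. Hence
\begin{equation}\label{eq:start}
\mu(Y_0)+\mu(Y)\ge\bigl(\tfrac13-\tfrac2{15}\bigr)\mu(C')=\tfrac15\mu(C').
\end{equation}
Fix $\sigma\in Y$, and call $\tau\in G$ \emph{good} if $\sigma\tau^2\in Y_0$. Below, $\omega$ is the form attached to $E_1$. There are two cases.

\emph{Case 1: the elements of $C'$ act on $V$ with order $3$.} Then $\mu(C')=2/3$, and $R^2_\sigma$ contains no nonzero coboundary. By Lemma \ref{lem:plane}(1) for $\Gamma=G_0$, at least $3/8$ of all $\nu\in G_0$ satisfy $R^2_\sigma(\nu)=V$. Then also $R^2_\sigma(\nu\sigma)=V$. We claim that $\nu$ or $\nu\sigma$ is good.

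If not, Lemma \ref{lem:move} gives $R^1_{\sigma\nu^2}(\nu)=V$, and gives $b\in R^1_{\sigma(\nu\sigma)^2}$ with $b(\nu\sigma)\ne0$. Every $a\in R^1_{\sigma\nu^2}$ has $a(\sigma)=a(\sigma\nu^2)=0$. Applying \eqref{eq:move} with $\tau=\nu$ and with $\tau=\nu\sigma$, we find
\[
e(a(\nu),b(\nu))=\omega_\sigma(a,b)=e(a(\nu),\sigma b(\nu\sigma)).
\]
So $b(\nu)=\sigma b(\nu\sigma)\ne0$. On the other hand,
\[
0=b(\sigma\nu\sigma\nu\sigma)=(1+\sigma+\sigma^2)b(\sigma)+(\sigma+\sigma^2)b(\nu)=b(\nu).
\]
This proves the claim. Since $[G:G_0]\le6$, the good $\tau$ have measure at least $1/16$. By \eqref{eq:fubini} and \eqref{eq:start}, $\mu(Y_0)\ge2/255$.

\emph{Case 2: the elements of $C'=C$ act on $V$ with order $2$.} Then $G$ acts on $V$ through $S_3$. Let $W_{12}\subset H^1(G,V)$ be the sum of the groups $W$ of the two curves. Evaluation $G_0\to\Hom(W_{12},V)$ is surjective, because its image is $G$-stable, $V$ is absolutely irreducible, and no nonzero class vanishes on $G_0$.

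Call $\tau$ \emph{admissible} if it acts on $V$ with order $3$ and $R^2_\sigma(\tau)=V$. Evaluation at an element acting with order $3$ is injective on coboundaries, and $R^2_\sigma$ contains at most one nonzero coboundary. By the surjectivity above, the admissible $\tau$ have measure at least $\frac13\cdot\frac38=\frac18$.

Let $\tau$ be admissible but not good. By Lemma \ref{lem:move}, for each $P\in V$ there are unique $a_P\in R^2_\sigma$ and $b_P\in R^1_{\sigma\tau^2}$ with
\[
a_P(\tau)=P=\tau b_P(\tau).
\]
We have $b_P(\sigma\tau^2)=0$, whereas $a_P(\sigma\tau^2)=\sigma(1+\tau)P$ runs through $V\ne(\sigma\tau^2-1)V$. So the linear maps $P\mapsto[a_P]$ and $P\mapsto[b_P]$ are different, and hence differ at two or more nonzero points. Also $[b_P]=0$ for at most one nonzero $P$, as $\sigma\tau^2$ acts with order $2$. So there is $P\neq 0$ with $[b_P]\notin\{0,[a_P]\}$.

At least a quarter of the functionals $f\in W_{12}^*$ have $f(a_P)=0$ and $f(b_P)=1$. For such an $f$, let $\nu\in G_0$ induce the map $c\mapsto f(c)P$, and put $\tau'=\nu\tau$. Then $c(\tau')=c(\tau)+f(c)P$ for all cocycles $c$ with class in $W_{12}$. Since $f(a_P)=0$, we still have $R^2_\sigma(\tau')=V$.

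We claim that $\tau'$ is good. If not, there is $b\in R^1_{\sigma\tau'^2}$ with $\tau b(\tau')=P$. As $e(P,P)=0$, formula \eqref{eq:move} gives, for all $a$,
\[
\omega_\sigma(a,b)=e\bigl(a(\tau)+(1+\tau)\sigma^{-1}a(\sigma),P\bigr)=\omega_\sigma(a,b_P).
\]
Since $R^1_\sigma=0$, this forces $b=b_P$. But $\tau b_P(\tau')=P+\tau P\ne P$, a contradiction.

Now fix in advance an element $\nu$ for each pair $(f,P)$ with $P\ne0$, and choose the pair uniformly at random. Left multiplication by $\nu$ preserves $\mu$. It makes each admissible $\tau$ that is not good into a good one with probability at least $1/12$. So the measure $g$ of the good $\tau$ satisfies $g\ge\frac1{12}(\frac18-g)$, that is, $g\ge\frac1{104}$. By \eqref{eq:fubini} and \eqref{eq:start}, $\mu(Y_0)\ge1/525$. This completes the proof of Theorem \ref{thm:pair}. \qed

\subsection{Proof of Theorem \ref{thm:heegner}}

Take $E_1=E$ and $E_2=E^{(d_K)}$, and let $d\in\cC$. At a prime $p\mid N$, the number $d_K$ is a local square, so $E_1^{(d)}$ and $E_2^{(d)}$ have the same local root number. At a prime $p\nmid N$, their local root numbers are the Hilbert symbols $(-1,d)_p$ and $(-1,dd_K)_p$. Hence
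\[
w(E_1,\cC)\,w(E_2,\cC)=\prod_{p<\infty}(-1,d_K)_p=(-1,d_K)_\infty=-1 .
\]
So Theorem \ref{thm:pair} applies. On the resulting Chebotarev subset, one of the two twists has corank $0$ and the other has corank $1$. By Theorem \ref{thm:converse}, these coranks are also their analytic and algebraic ranks. Since the analytic and algebraic ranks of $E^{(d)}$ over $K$ are the sums of those of $E_1^{(d)}$ and $E_2^{(d)}$ over $\Q$, the theorem follows. \qed

\end{document}
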